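\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{propo}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\DD}{\mathbb D}
\newcommand{\HH}{\mathbb H}
\newcommand{\NN}{\mathcal N}
\newcommand{\cone}{\mathcal C}
\newcommand{\pc}{\mathcal{PC}}
\newcommand{\hZ}{\widehat Z}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dens}{\operatorname{dens}}
\newcommand{\area}{\operatorname{area}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title[Ergodicity of quadratic polynomials]{Ergodicity of quadratic polynomials\\ with a neutral fixed point}
\author{Claude}
\date{Autonomous unpublished manuscript}
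\subjclass[2020]{Primary 37F50; Secondary 37A40, 37F25}

\begin{abstract}
We prove that, for every irrational $\alpha$, the polynomial $P_\alpha(z)=e^{2\pi i\alpha}z+z^2$ and all its iterates are \emph{ergodic} with respect to Lebesgue measure on the Julia set. This applies to the Cremer and Siegel Julia sets of positive area found by Buff and Ch\'eritat. It settles the ergodicity problem for all quadratic polynomials that are not infinitely renormalizable. The main step is to find a sequence of scales at the critical value, depending only on $\alpha$, at which the images of every set of positive area become almost full.
\end{abstract}
\maketitle

\renewcommand{\thethm}{\Alph{thm}}
\section*{Introduction}
The subject of this paper is the ergodic decomposition of Lebesgue measure on the Julia sets of the maps
\[P_\alpha(z)=e^{2\pi i\alpha}z+z^2,\qquad \alpha\in\RR\setminus\mathbb Q.\]

A rational map $f$ is \emph{ergodic} on its Julia set $J(f)$ if every measurable set $E\subset J(f)$ with $f^{-1}(E)=E$ has zero or full area in $J(f)$. Whether a rational map is ergodic, or at least has finitely many ergodic components, is an old problem; see \cite{BiL}. For interval maps, finiteness was proved by Blokh and Lyubich \cite{BlL} by means of a density lemma at the critical points. For complex polynomials, ergodicity is known when there are small neighborhoods of the critical point that typical orbits enter with bounded distortion \cite{Pr}. This covers the Feigenbaum Julia sets of positive area of Avila and Lyubich \cite{AL}. It does not cover maps with an irrationally neutral fixed point.

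The set $J(P_\alpha)$ has zero area for almost every $\alpha$ \cite{PZ}. However, Buff and Ch\'eritat \cite{BC} found both Cremer and Siegel parameters for which its area is positive. By a theorem of Lyubich \cite{Ly83}, almost every orbit in $J(P_\alpha)$ tends to the \emph{postcritical set} $\pc(P_\alpha)$. For $\alpha$ of high type, Cheraghi \cite{Ch1,Ch2} showed that this attractor has zero area and is the limit set of almost every such orbit. In the same class, Avila and Cheraghi \cite{AC} showed that it is uniquely ergodic. More recently, Dudko and Lyubich \cite{DL} obtained a priori bounds for all rotation numbers, and Lim \cite{Lim} deduced that $\pc(P_\alpha)$ always has zero area. P\'erez-Marco \cite{PM26} has proved the unique ergodicity of non-linearizable hedgehogs.

These results describe where typical orbits go. They leave open whether the orbits get there in measurably different ways. That can happen: under $z\mapsto e^z$ almost all orbits have the same limit set, and yet Lebesgue measure is not ergodic \cite{Ly87}. We show that it does not happen for $P_\alpha$.

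\begin{thm}\label{T:ergodic}
For every irrational $\alpha$, the map $P_\alpha$ and all its iterates are ergodic on $J(P_\alpha)$.
\end{thm}

The statement has content when $J(P_\alpha)$ has positive area. To our knowledge it was not known for any such $\alpha$, even of high type.

\begin{cor}\label{C:quadratic}
Every quadratic polynomial that is not infinitely renormalizable is ergodic on its Julia set.
\end{cor}

We do not treat infinitely renormalizable maps. Theorem~\ref{T:ergodic} comes from the following counterpart of the real density lemma. Let $q_n$ be the denominators of the convergents of $\alpha$, let $v$ be the critical value of $P_\alpha$, and put $r_n=|P_\alpha^{q_n}(v)-v|$.

\begin{thm}\label{T:density}
For every irrational $\alpha$ there is an infinite set $\NN\subset\mathbb N$ with the following property. For every measurable $E\subset J(P_\alpha)$ of positive area there are integers $t_n\geq0$ such that
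\[\lim_{n\in\NN,\ n\to\infty}\frac{\area\big(P_\alpha^{t_n}(E)\cap B(v,r_n)\big)}{\area B(v,r_n)}=1.\]
\end{thm}

The essential point is that $\NN$ does not depend on $E$. The two theorems also remove the high type condition from two known statements.

\begin{cor}\label{C:limit}
For every irrational $\alpha$, almost every point of $J(P_\alpha)$ has limit set $\pc(P_\alpha)$. If the basin of an invariant measure meets $J(P_\alpha)$ in a set of positive area, then it contains almost all of $J(P_\alpha)$.
\end{cor}

Let us explain the difficulty. The attractor is surrounded by curves $\Gamma_n$, where $\Gamma_n$ is nearly invariant for $q_n$ iterates. If every orbit came close to every $\Gamma_n$, ergodicity would follow from the Koebe theorem. But an orbit passing near the critical point may be thrown deep into a region that behaves like a Siegel disk for many levels, and it then skips those levels. This is the mechanism behind the examples of positive area. Two families of orbits might therefore keep overtaking one another and never visit the same level.

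We exclude this by measuring the \emph{depth} of a point with Green functions. From one level to the next, fjords are cut into the apparent Siegel disk. We show that all deep points lose a comparable amount of depth, and that every shallow point is next to a fjord. An elementary argument then yields infinitely many levels at which all the relevant points are shallow simultaneously.

The proof rests on the pseudo-Siegel bounds of \cite{DL} and on the zero area theorem of \cite{Lim}. External maps and quasi-invariant curves go back to P\'erez-Marco \cite{PM97,PM26}, and estimates like those of Section~\ref{S:prelim} appear in the work of Dudko and Lim \cite{DLi}. Fjords are used as a source of porosity in \cite{Ch1,Ch2,Lim}. Our selection of levels is related to the bookkeeping of heights in \cite{Yo} and \cite[Section 3]{AC}.

\renewcommand{\thethm}{\thesection.\arabic{thm}}
\section{Pseudo-Siegel disks and the external map}\label{S:prelim}

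\subsection{Notation}
We write $f=P_\alpha$, $c_0$ for the critical point, and $c_j=f^j(c_0)$. Thus
\[f(z)-c_1=(z-c_0)^2,\qquad |c_1|=1/4.\]
Let $\|x\|=\dist(x,\ZZ)$. Recall that $1/(2q_{n+1})<\|q_n\alpha\|<1/q_{n+1}$ and $q_{n+2}\geq 2q_n$. Any $q_n$ consecutive multiples of $\alpha$ cut $\RR/\ZZ$ into arcs of lengths between $1/(2q_n)$ and $2/q_n$.

The level $n$ is always assumed to be large. The word ``bounded'' and the symbols $\lesssim$, $\asymp$ refer to constants independent of $n$. We use the Koebe theorem and Beurling's estimate freely \cite{Po}. The latter is mostly needed in this form: if $D\subset\CC$ is simply connected and $X\subset\partial D$ has harmonic measure $\gtrsim1$ from $y$, then
\begin{equation}\label{E:beurling}
\dist(y,X)\lesssim\min\{\dist(y,\partial D),\ \diam X\}.
\end{equation}

Call $\alpha$ \emph{noble} if its partial quotients are eventually equal to $1$. Until Section~\ref{SS:limit} we assume that $\alpha$ is noble, and the constants do not depend on $\alpha$. The closure $Z$ of the Siegel disk is then a Jordan disk with $c_0\in\partial Z$, and $f|\partial Z$ is conjugate to the rotation by $\alpha$. This defines $c_j\in\partial Z$ for $j<0$.

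Put $\Omega=\CC\setminus Z$ and $d(z)=\dist(z,Z)$, and let $B_\Omega(z,R)$ denote hyperbolic balls of $\Omega$. Let $\psi:\HH\to\Omega$ be the universal covering with $\psi(\zeta+1)=\psi(\zeta)$ and $\psi(0)=c_0$. The map $f|\partial Z$ lifts to a homeomorphism $\tau$ of $\RR$, the \emph{external map}. We denote by $x_j$ any real point with $\psi(x_j)=c_j$, taking $x_0=0$. The \emph{combinatorial length} of an interval is its length in the coordinate in which $\tau$ is a translation.

The points $c_j$ and $x_j$ with $|j|\leq4q_n$ are the \emph{marked points} of level $n$. They cut $\RR$ into \emph{cells} of level $n$. A cell has combinatorial length at most $2/q_n$, and an interval of combinatorial length $\lesssim1/q_n$ meets a bounded number of cells. At a marked point $x$, let $\ell_n(x)$ be the length of the cell to its right. Extend $\ell_n$ linearly over each cell.

\subsection{Pseudo-Siegel bounds}
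\begin{thm}[Dudko--Lyubich \cite{DL}]\label{T:DL}
There is a universal $K_0$ such that, for every noble $\alpha$ and every large $n$, there is a closed Jordan disk $\hZ_n$ with the following properties.
\begin{itemize}
\item[(a)] It is the union of $Z$ and the images under $\psi$ of finitely many closed half-disks, whose diameters lie in $\RR$ and contain no marked point of level $n$.
\item[(b)] The map $f$ is injective on $\hZ_n$.
\item[(c)] For any four consecutive marked points on $\partial\hZ_n$ there is a $K_0$-quasiconformal embedding $\chi:\DD\to\CC$ such that $\chi^{-1}(\hZ_n)=\{\Im z\leq0\}$. It sends $\pm1/4,\pm3/4$ to these points, and its image contains no other marked point.
\end{itemize}
\end{thm}

These are the uniform pseudo-Siegel bounds of \cite[Definition 1.4 and Section 11]{DL}, where $\hZ_n$ is denoted by $\hZ^{n-1}$. The construction is summarized in \cite[Section 2.1]{DLi}. Let us indicate how it gives the form above.

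The half-disks are bounded by the \emph{dams} of levels $m\geq n-1$. A dam of level $m$ stays at combinatorial distance at least $M'\|q_{m+1}\alpha\|$ from the points $c_j$ with $-q_{m+1}<j\leq0$, where $M'$ is a large constant. Hence it covers no marked point.

The geometric bounds are stated in \cite{DL} for a nest of tilings of $\partial\hZ_n$, starting with the tiling by $c_{1-q_n},\dots,c_0$. The nest has bounded combinatorics and bounded inner and outer geometry. This means that the welding of $\partial\hZ_n$ is uniformly quasisymmetric on any bounded number of consecutive tiles. The arc between two adjacent marked points lies in one top tile and contains a tile of bounded generation. The Ahlfors--Beurling extension then gives (c).

We call the maps $\chi$ the \emph{charts} of level $n$, and write $\DD^+=\DD\cap\HH$ and $\DD'=\{|z|<9/10\}$. Charts are uniformly quasisymmetric on compact subsets of $\DD$. Let $\rho_n(j)$ be the distance from a marked point $c_j$ to the other marked points of level $n$. Then $\rho_n(j)\asymp\diam\chi(\DD')$ for every chart containing $c_j$.

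\subsection{Real bounds and cones}
\begin{lem}\label{L:real}
\begin{itemize}
\item[(a)] Adjacent cells of level $n$ have comparable lengths. In particular, an interval of combinatorial length $\lesssim1/q_n$ containing $x$ has length $\lesssim\ell_n(x)$.
\item[(b)] There is $\lambda<1$ such that $\ell_{n+k}\lesssim\lambda^k\ell_n$.
\item[(c)] For $j=0,1$ we have $\ell_n(x_j)\asymp|x_{j+q_n}-x_j|\asymp\ell_{n+1}(x_j)$.
\end{itemize}
\end{lem}

\begin{proof}
From any point of a semicircle in $\HH$, its diameter has harmonic measure $1/2$. Suppose that a point of $\chi(\DD^+)$ sees an arc of $\partial\hZ_n$ between adjacent marked points with harmonic measure $\omega$ in $\chi(\DD^+)$. By Theorem~\ref{T:DL}(a), its lift to $\HH$ sees the corresponding cell with harmonic measure at least $\omega/2$.

Thus a lift $\zeta$ of $\chi(i/2)$ sees each of three consecutive cells with harmonic measure $\gtrsim1$. The middle cell has length $\asymp\Im\zeta$ and lies within distance $\lesssim\Im\zeta$ of $\zeta$. The other two have length $\gtrsim\Im\zeta$. This proves (a).

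For a universal $k$, every cell of level $n$ contains at least two cells of level $n+k$, so (a) implies (b). The interval in (c) is a union of boundedly many cells of level $n$, and also of level $n+1$.
\end{proof}

\begin{lem}\label{L:cone}
Fix $A\geq1$. Let $x_j$ be marked at level $n$, and suppose that $|\Re\zeta-x_j|\leq A\Im\zeta$ and $\Im\zeta\leq A\ell_n(x_j)$. Then
\[|\psi(\zeta)-c_j|\asymp d(\psi(\zeta))\lesssim\rho_n(j).\]
The ratio $d(\psi(\zeta))/\rho_n(j)$ is $\asymp1$ if $\Im\zeta\asymp\ell_n(x_j)$, and it tends to $0$ uniformly as $\Im\zeta/\ell_n(x_j)\to0$.
\end{lem}

\begin{proof}
Take a chart with $\chi(1/4)=c_j$, and let $w_t=\chi(1/4+it)$ for $0<t\leq1/2$. By quasisymmetry, $|w_t-c_j|\asymp d(w_t)\lesssim\rho_n(j)$.

As in the previous proof, the lift of $w_t$ sees both cells adjacent to $x_j$ with harmonic measure $\gtrsim1$. So these lifts descend, within a fixed cone, from height $\asymp\ell_n(x_j)$ to the point $x_j$. Hence $\psi(\zeta)$ is at bounded hyperbolic distance from some $w_t$, and the Koebe theorem applies. The last assertion holds because the hyperbolic distance from $w_{1/2}$ to $w_t$ is bounded in terms of $t$.
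\end{proof}

Define the \emph{base points} $b_n=\psi(i\ell_n(0))$. Consecutive base points are at bounded hyperbolic distance. Since $r_n=|c_{1+q_n}-c_1|=|c_{q_n}-c_0|^2$, we have
\begin{equation}\label{E:scales}
r_n\asymp\rho_n(1)\asymp|b_n-c_0|^2\asymp d(b_n)^2,\qquad r_n\lesssim r_m\ \text{ for } n\geq m.
\end{equation}

\begin{lem}\label{L:mirror}
For all $A,\varepsilon>0$ there is $R$ such that $f(B_\Omega(b_n,R))$ covers all but a fraction $\varepsilon$ of the disk $B(c_1,Ar_n)$.
\end{lem}

\begin{proof}
By Lemma~\ref{L:cone}, there is $k=k(A)$ such that $B(c_0,\sqrt{Ar_n})\subset\chi(\DD')$ for a chart of level $n-k$. By Theorem~\ref{T:DL}(b), every point other than $c_1$ has a preimage outside $\hZ_{n-k}$. So $f\circ\chi(\DD'\cap\DD^+)$ covers $B(c_1,Ar_n)\setminus\{c_1\}$. For small $\eta$, the part of $\DD'$ with $0<\Im z<\eta$ contributes a small fraction of the area. The rest is sent by $\chi$ to a bounded hyperbolic distance from $b_n$.
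\end{proof}

\subsection{Inverse branches}\label{SS:branches}
The map $f^k:f^{-k}(\Omega)\to\Omega$ is a covering between punctured disks, and $f^{-k}(\Omega)\subsetneq\Omega$ for $k\geq1$. Let $I$ be an open interval containing none of the points $x_1,\dots,x_k$. There is a univalent map $\sigma:\HH\to\HH$ with
\[f^k\circ\psi\circ\sigma=\psi,\qquad \sigma|I=\tau^{-k}.\]
It extends by reflection to a univalent map of $\CC\setminus(\RR\setminus I)$. By the Schwarz lemma it sends the half-disk on $I$ into the half-disk on $\sigma(I)$. As a self-map of $\HH$ which is not a M\"obius map, it has positive Schwarzian derivative on $I$.

\subsection{Arbitrary rotation numbers}\label{SS:limit}
Now let $\alpha$ be any irrational number. Its $k$th \emph{noble approximant} is obtained by replacing all partial quotients after the $k$th by $1$.

\begin{thm}[Dudko--Lyubich, Lim]\label{T:hedgehog}
The closed Siegel disks of the noble approximants converge in the Hausdorff topology to a full continuum $Z$, the Mother Hedgehog of $f$. The map $f:Z\to Z$ is a homeomorphism, and $\partial Z=\pc(f)$ has zero area.
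\end{thm}

See \cite[Theorem 1.2 and Section 1.2]{DL} and \cite[Theorem A and Section 1.2]{Lim}. We keep the notation $\Omega$, $d$, $\psi$ for this set $Z$. After passing to a subsequence of approximants, the coverings $\psi$ converge by the Carath\'eodory theorem, and so do all the points $c_j$ and $x_j$.

By Lemma~\ref{L:real}, the limit points $x_j$ are distinct and dense. They define the homeomorphism $\tau$ and the combinatorial length. The branches $\sigma$ converge as well. Therefore the statements of Lemmas~\ref{L:real}--\ref{L:mirror}, the relations \eqref{E:scales}, and the existence of the branches $\sigma$ hold for every irrational $\alpha$.

\section{Dynamics near the attractor}\label{S:dynamics}
In this section $\alpha$ is an arbitrary irrational number, and the constants may depend on it. Distances between points of $\Omega$ are hyperbolic.

\subsection{Quasi-invariant curves}
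Let $\Gamma_n$ be the image under $\psi$ of the graph of $\ell_n$. A point $\psi(x+iy)$ is \emph{below} $\Gamma_n$ if $y<\ell_n(x)$, and \emph{above} it if $y>\ell_n(x)$. Let $A_n\subset\Omega$ be the compact region between $\Gamma_n$ and $\Gamma_{n+1}$, including both curves. For a small $\kappa>0$, define the \emph{critical cone}
\[\cone=\{\psi(x+iy):\ y>0,\ y\geq\kappa\|x\|\}.\]
The next lemma says that an orbit can jump across $\Gamma_n$ only from this cone.

\begin{lem}\label{L:crossing}
There are $\kappa$ and $R_0$ such that, if $w\in\Omega\setminus\cone$ is at distance at least $R_0$ from $\Gamma_n$, then $f(w)$ belongs to $\Omega$ and lies on the same side of $\Gamma_n$ as $w$.
\end{lem}

\begin{proof}
We first show that $\tau$ extends univalently to a disk of radius $\asymp\|x\|$ about each $x\notin\ZZ$. By compactness it suffices to consider $x$ near $0$. Then $x$ lies in an interval $I=[x_{q_{m+2}},x_{q_m}]$ for some $m$. By Lemma~\ref{L:real},
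\[|I|\asymp\dist(I,0),\qquad |\tau(I)|\asymp\dist(\tau(I),x_1).\]
The claim follows from the Koebe theorem for the branch $\sigma$ with $k=1$. The extension satisfies $f\circ\psi=\psi\circ\tau$.

Write $w=\psi(x+iy)$ with $y<\kappa\|x\|$, and fix a large $T$. If $\kappa$ is small, then $\tau$ is almost affine on $B(x,Ty)$. In particular $f(w)=\psi(x'+iy')$, where $x'+iy'=\tau(x+iy)$. Take $R_0$ large in terms of $T$.

If $w$ is below $\Gamma_n$, the interval $[x-Ty,x+Ty]$ meets at most three cells. Its image has combinatorial length at most $6/q_n$, contains $x'$, and has length at least $Ty'$. So $Ty'\lesssim\ell_n(x')$, and $f(w)$ is below $\Gamma_n$.

If $w$ is above $\Gamma_n$, all cells meeting $[x-2y,x+2y]$ are much shorter than $y$. Suppose that $y'\leq\ell_n(x')$. Then an interval of length $\asymp y'$ about $x'$ meets at most three cells. Its preimage is a subinterval of $[x-2y,x+2y]$, of length $\asymp y$, that meets boundedly many cells. This is impossible.
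\end{proof}

\begin{lem}\label{L:transport}
For $0\leq k\leq q_n$ there is a branch of $f^{-k}$, with hyperbolic derivative $\asymp1$ at $b_n$, that sends $b_n$ to a bounded distance from $\psi(x_{-k}+i\ell_n(x_{-k}))$. Consequently, every point of $\Gamma_n\cup\Gamma_{n+1}$ is at bounded distance from the image of $b_n$ under an inverse branch with hyperbolic derivative $\asymp1$.
\end{lem}

\begin{proof}
The interval $I=(x_{q_n},x_{q_{n-1}})$ contains $0$ and none of $x_1,\dots,x_{q_n}$. It contains $I'=[0,x_{-q_n}]$. By Lemma~\ref{L:real},
\[|I'|\asymp\dist(I',\partial I)\asymp\ell_n(0),\qquad |\tau^{-k}(I')|\asymp\ell_n(x_{-k}).\]
The first assertion follows from the Koebe theorem for the branch $\sigma$ on $I$. Every point of $\RR$ is within combinatorial distance $2/q_n$ of one of these points $x_{-k}$, which gives the second assertion for $\Gamma_n$. It holds for $\Gamma_{n+1}$ because $b_n$ is at bounded distance from $b_{n+1}$.
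\end{proof}

\subsection{Propagation of density}
Fix a measurable set $E\subset J(f)$, and write $\dens(X,O)=\area(X\cap O)/\area(O)$. A sequence of points $o_n\in\Omega$ with $d(o_n)\to0$ is \emph{saturated} if, for every $R$, there are integers $t_n\geq0$ with
\[\dens\big(f^{t_n}(E),B_\Omega(o_n,R)\big)\to1.\]
The index may run through a subsequence. For fixed $R$ and large $n$ these balls are simply connected, and all inverse branches of iterates of $f$ have bounded distortion on them.

\begin{lem}\label{L:saturated}
If $(o_n)$ is saturated and $o_n$ is at bounded distance from $A_n$, then $(b_n)$ is saturated along the same indices.
\end{lem}

\begin{proof}
We claim that there is $R_1$ such that the orbit of almost every $w\in B_\Omega(o_n,1)$ comes within distance $R_1$ of $\Gamma_n\cup\Gamma_{n+1}$. If $w\notin A_n$, this happens at time $0$.

Almost every orbit starting in $A_n$ leaves $A_n$. Indeed, Fatou orbits escape or land in $Z$, and almost every Julia orbit tends to $\pc(f)$ by \cite{Ly83}. Let $w'$ be the last point of the orbit before its first exit, and suppose that $w'$ is far from both curves. Since $\ell_n(0)\asymp\ell_{n+1}(0)$, a point of $\cone$ far from both curves is above both or below both. So $w'\notin\cone$, and Lemma~\ref{L:crossing} gives $f(w')\in A_n$. This contradiction proves the claim.

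Fix $R$. By Lemma~\ref{L:transport}, a ball of bounded radius about the iterate of $w$ just found contains a univalent preimage of $B_\Omega(b_n,R)$ of definite size. Pull this ball back to $w$. We obtain a round disk about $w$ and a set $O_w$ occupying a definite fraction of it, such that an iterate of $f$ maps $O_w$ onto $B_\Omega(b_n,R)$ with bounded distortion. Inverse branches contract the hyperbolic metric, so $O_w\subset B_\Omega(o_n,R')$, where $R'$ does not depend on $n$ or $w$.

By the Vitali covering lemma, a disjoint family of the sets $O_w$ fills a definite fraction of $B_\Omega(o_n,R')$. Some image of $E$ has density $1-o(1)$ in this ball, and hence in one of the sets $O_w$. A further image has density $1-o(1)$ in $B_\Omega(b_n,R)$.
\end{proof}

\begin{lem}\label{L:orbit}
Let $z\in E$ be a Lebesgue density point of $E$ whose orbit $z_t=f^t(z)$ stays in $\Omega$ and satisfies $d(z_t)\to0$.
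\begin{itemize}
\item[(a)] For every $R$, $\dens(f^t(E),B_\Omega(z_t,R))\to1$ as $t\to\infty$.
\item[(b)] For every $A$, as $t\to\infty$ through times with $z_t\in\cone$,
\[\dens\big(f^{t+1}(E),B(z_{t+1},r)\big)\to1\quad\text{uniformly for } 0<r\leq A|z_{t+1}-c_1|.\]
\end{itemize}
\end{lem}

\begin{proof}
The pullbacks of $B_\Omega(z_t,R)$ to $z$ have bounded distortion, and they shrink because $z\in J(f)$. This gives (a). In the same way, the density of $f^t(E)$ in $B(z_t,r)$ tends to $1$ uniformly for $r\leq d(z_t)/2$.

If $z_t\in\cone$, then $z_t$ is at bounded distance from some $b_m$. Hence $d(z_t)^2\asymp|z_{t+1}-c_1|\asymp r_m$. For a small fixed $c$ and $r\leq c|z_{t+1}-c_1|$, part (b) follows from the previous paragraph. For the other values of $r$ it follows from (a) and Lemma~\ref{L:mirror}.
\end{proof}

\section{Geometry of the fjords and the selection of levels}\label{S:geometry}

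\subsection{Levels that cannot be skipped}
The goal of this section is the following statement. At certain levels $n$, every point near the critical value that lies below $\Gamma_{n+1}$ has a definite piece of $A_n$ next to it.

\begin{propo}\label{P:main}
For every irrational $\alpha$ there are an infinite set $\NN\subset\mathbb N$, a neighborhood $U$ of $c_1$, and a constant $C$ with the following property. If $n\in\NN$ and $y\in U\cap\Omega$ is below $\Gamma_{n+1}$, then there is $o\in A_n$ with
\begin{equation}\label{E:hole}
|y-o|\leq C\,d(o),\qquad d(o)\leq C\big(|y-c_1|+r_{n+1}\big).
\end{equation}
\end{propo}

Nothing else from this section is used later, so the reader may wish to look at Section~\ref{S:ergodicity} first. In Sections~\ref{SS:domains}--\ref{SS:shallow} the number $\alpha$ is noble and the constants do not depend on it.

\subsection{A nest of domains}\label{SS:domains}
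For $m\geq2$, the points $x_1,\dots,x_m$ cut $\RR$ into \emph{gaps}. The images under $\psi$ of the semicircles on these gaps are the \emph{sides} of a Jordan curve through $c_1,\dots,c_m$. Let $D(m)$ be the domain inside this curve. It consists of $Z\setminus\{c_1,\dots,c_m\}$ and the images of the open half-disks on the gaps. These domains decrease with $m$.

Let $g_m$ be the Green function of $D(m)$ with pole at the fixed point $0$, extended by zero. The conformal radius of $D(m)$ is at most $4|c_1|=1$. So the functions $g_m$ are uniformly bounded away from the pole, and by Beurling's estimate
\begin{equation}\label{E:holder}
g_m(y)\lesssim|y-c_1|^{1/2}\qquad\text{for }|y-c_1|\leq1/8.
\end{equation}

The branch of $f^{-1}$ fixing $0$ is defined on $D(m)$. By Section~\ref{SS:branches}, it maps $D(m)$ into $D(m-1)$. Hence
\begin{equation}\label{E:monotone}
g_{m-k}(c_{j-k})\geq g_m(c_j)\qquad\text{for } j\leq0,\ 0\leq k\leq m-2.
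\end{equation}

Put $N=q_n$. We use the points $c_j$ with $-3N\leq j\leq0$ as \emph{reference points} of level $n$. They lie inside all the domains $D(m)$.

\begin{lem}\label{L:local}
The following hold in $D=D(4N)$.
\begin{itemize}
\item[(a)] Each reference point $c_j$ is at bounded hyperbolic distance in $D$ from a point $p_j\in\Omega$. A lift of $p_j$ lies in the half-disk on the gap containing $x_j$, at bounded distance in $\HH$ from $x_j+i\ell_n(x_j)$.
\item[(b)] Reference points with $\|(j-j')\alpha\|\lesssim1/N$ are at bounded hyperbolic distance in $D$.
\item[(c)] We have $g_{4N}(c_j)\gtrsim1/N$ for some $j\in(-N,0]$.
\end{itemize}
\end{lem}

\begin{proof}
By Theorem~\ref{T:DL}(a), $D$ contains $\hZ_n\setminus\{c_1,\dots,c_{4N}\}$. Let $\chi$ be a chart and $\rho=\diam\chi(\DD')$. We first prove the following.

\smallskip
$(*)$ \emph{If $x\in Z\cap\chi(\DD')$ is at distance at least $\varepsilon\rho$ from $c_1,\dots,c_{4N}$, then $B(x,\eta\rho)\subset D$ for some $\eta=\eta(\varepsilon)$.}
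\smallskip

For small $\eta$, the disk $B'=B(x,\sqrt\eta\,\rho)$ meets $\partial\hZ_n$ only over one gap $I$. Let $w\in B(x,\eta\rho)\setminus\hZ_n$. By Beurling's estimate, Brownian motion from $w$ hits $Z$ before leaving $B'$ with probability more than $1/2$. When it does, its lift to $\HH$ ends in $I$. So the lift of $w$ lies in the half-disk on $I$. This proves $(*)$. It follows that such a point $x$ is at bounded distance in $D$ from $\chi(-i/2)$.

For (a), take a chart with $\chi(1/4)=c_j$. Apply $(*)$ to $x=c_j$, and let $p_j=\chi(1/4+it)$ for a small fixed $t$.

Next, near each marked point choose the point $\chi(1/4-it)$ in the corresponding chart. By quasisymmetry, consecutive chosen points can be joined within a set $\chi(\DD')$ by an arc of bounded hyperbolic length in the interior of $\hZ_n$. These arcs form a closed curve $\gamma$ of length $\lesssim N$ in $D$, homotopic to $\partial\hZ_n$ within the union of the sets $\chi(\DD')$. Together with $(*)$, this proves (b).

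For (c), suppose first that $0$ lies in none of the sets $\chi(\DD')$. Then $\gamma$ winds around $0$. Since its length is $\lesssim N$, it contains a point where $g_{4N}\gtrsim1/N$. Harnack's inequality gives (c).

Suppose now that $0\in\chi(\DD')$. We claim that $|c_i|\geq\varepsilon\rho$ for $1\leq i\leq4N$, with $\varepsilon$ universal. Otherwise, consider the branch of $f^{1-i}$ sending $c_i$ to $c_1$. It is defined and uniformly bounded on a disk of radius $\asymp\rho$ about $c_i$. On $\hZ_n$ it is the continuation of $(f|Z)^{1-i}$, so it fixes $0$. The Schwarz lemma gives $|c_1|\lesssim\varepsilon$, which is false for small $\varepsilon$. So $(*)$ applies to $x=0$. Thus $0$ is at bounded distance from a reference point, and (c) holds again.
\end{proof}

Parts (a) and (b) also hold in the larger domains $D(m)$ with $m\leq4N$. Define
\[D_n=D(3q_n),\qquad h_n=g_{3q_n},\]
and call $h_n(y)$ the \emph{depth} of $y$ at level $n$. Let $\Phi_n:D_n\to\DD$ be a conformal map with $\Phi_n(0)=0$.

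\begin{lem}\label{L:uniform}
For reference points of level $n$ we have $g_{2N}(c_j)\asymp g_{3N}(c_j)\asymp1/N$, and
\begin{equation}\label{E:bilip}
|\Phi_n(c_j)-\Phi_n(c_{j'})|+1/N\asymp\|(j-j')\alpha\|+1/N.
\end{equation}
The points $\Phi_n(c_1),\dots,\Phi_n(c_N)$ cut $\partial\DD$ into arcs of length $\asymp1/N$.
\end{lem}

\begin{proof}
Each gap of $x_1,\dots,x_N$ contains exactly one $x_j$ with $-N<j\leq0$. From $p_j$, and hence from $c_j$, the side of $D(N)$ over this gap has harmonic measure $\gtrsim1$. One of the $N$ sides has harmonic measure at most $1/N$ from $0$. For the corresponding index $j_*$ we get $g_N(c_{j_*})\lesssim1/N$.

Given $j\in(-N,0]$, choose $k\in[0,N)$ with $\|(j-k-j_*)\alpha\|\leq2/N$. By \eqref{E:monotone} and Lemma~\ref{L:local}(b),
\[g_{2N}(c_j)\leq g_N(c_{j-k})\lesssim1/N.\]
If $j$ is the index in Lemma~\ref{L:local}(c), then $g_{3N}(c_{j-k})\geq g_{4N}(c_j)\gtrsim1/N$ for $0\leq k<N$. By Lemma~\ref{L:local}(b), both bounds extend to all reference points.

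Each of the $N$ arcs has harmonic measure $\gtrsim1$ from its point $\Phi_n(c_j)$. So it has length $\gtrsim1/N$, and it comes within $O(1/N)$ of that point. By Lemma~\ref{L:local}(b), its two neighbors also come within $O(1/N)$ of that point. Hence either the arc or its complement has length $\lesssim1/N$. The complement contains the other $N-1$ arcs, so the first alternative holds. The arcs occur in the same cyclic order as the gaps, and \eqref{E:bilip} follows.
\end{proof}

\subsection{Deep points lose depth at a common rate}
Let $\delta_n=\sup(h_n-h_{n+1})$ be the largest loss of depth between levels $n$ and $n+1$.

\begin{lem}\label{L:loss}
There is a universal $C_1\geq4$ such that, if $h_{n+1}(y)>C_1/q_n$, then
\[h_n(y)-h_{n+1}(y)\geq\delta_n/C_1-C_1/q_n.\]
\end{lem}

\begin{proof}
Put $N=q_n$, $N'=q_{n+1}$ and $Y=\{h_{n+1}\geq4/N\}$. Consider the positive harmonic functions
\[u=g_{3N}-h_{n+1},\qquad \tilde u=g_{2N}-h_{n+1}+C/N'\]
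on $D_{n+1}$, where $C/N'$ bounds $h_{n+1}$ at the reference points of level $n+1$. By \eqref{E:monotone},
\begin{equation}\label{E:shift}
u(c_j)\leq\tilde u(c_{j-k})\qquad\text{for } -2N'<j\leq0,\ 0\leq k\leq N.
\end{equation}

The function $g_{2N}-g_{3N}$ is positive and harmonic on $D_n$, and is $\lesssim1/N$ at the reference points of level $n$. By Harnack's inequality and the maximum principle, it is $\lesssim1/N$ on $\{h_n\geq1/N\}$. Hence
\begin{equation}\label{E:compare}
\tilde u\leq u+O(1/N)\qquad\text{on } Y.
\end{equation}

For $y\in Y$, let $P_y(j)$ be the Poisson kernel of $\DD$ with base point $\Phi_{n+1}(y)$, evaluated at the radial projection of $\Phi_{n+1}(c_j)$. Apply the Poisson formula on the circle of radius $1-1/N'$, together with Harnack's inequality and Lemma~\ref{L:uniform}. For every positive harmonic function $w$ on $D_{n+1}$ and $0\leq k\leq N$, we get
\begin{equation}\label{E:poisson}
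w(y)\asymp\frac1{N'}\sum_{-N'<j\leq0}P_y(j-k)\,w(c_{j-k}).
\end{equation}
By \eqref{E:bilip}, the projections of $N$ consecutive orbit points are $O(1/N)$-dense in the circle, and boundedly many lie in any arc of length $1/N$. The kernel varies by a bounded factor on such arcs. So, for each $j$, the mean of $P_y(j-k)$ over $0\leq k<N$ is $\asymp1$.

Insert \eqref{E:shift} in \eqref{E:poisson} and average over $k$. This gives
\[\tilde u(y)\gtrsim\frac1{N'}\sum_ju(c_j)\asymp u(0),\qquad
u(y)\lesssim\frac1{N'}\sum_j\tilde u(c_{j-N})\asymp\tilde u(0).\]
With \eqref{E:compare}, we conclude that $\sup_Yu\lesssim u(y)+1/N$ for every $y\in Y$.

Finally, $h_n$ is subharmonic off $0$ and vanishes near infinity. Outside $Y$ it is therefore at most $\sup_Yu+4/N$. Thus $\delta_n\leq\sup_Yu+4/N$, and the lemma follows.
\end{proof}

The proof also shows that
\begin{equation}\label{E:finite}
\delta_n\lesssim1/q_n+\max\{h_n(c_j):\ -q_{n+1}<j\leq0\}.
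\end{equation}

\subsection{Shallow points are next to a fjord}\label{SS:shallow}
We need two classical facts. The first is Yoccoz's lemma \cite[Appendix B]{dFdM}. Suppose that a diffeomorphism with negative Schwarzian derivative maps each of the adjacent intervals $\Delta_1,\dots,\Delta_s$ onto the next. If $|\Delta_1|$ and $|\Delta_s|$ are both comparable to the total length $L$, then
\[|\Delta_i|\asymp L/\min\{i,s+1-i\}^2,\]
with constants independent of $s$.

The second concerns a univalent map $F:\DD\to\CC$ omitting a value $e$. Let $w_1,\dots,w_k$ satisfy $1-|w_i|\asymp1/k$, with boundedly many in each hyperbolic unit ball. Then
\begin{equation}\label{E:row}
|F(w_i)-F(0)|\lesssim|F(0)-e|\qquad\text{for at least $9/10$ of the indices } i.
\end{equation}
Indeed, by Prawitz's theorem the circular means of the subharmonic function $|F-F(0)|^{1/4}$ are $\lesssim|F'(0)|^{1/4}$ \cite{Po}. By the sub-mean inequality, so is its mean over the points $w_i$. Now use Chebyshev's inequality and $|F'(0)|\leq4|F(0)-e|$.

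\begin{lem}\label{L:shallow}
For every $K$ there is $C$ such that, if $y\in\Omega$ is below $\Gamma_{n+1}$ and $h_{n+1}(y)\leq K/q_n$, then \eqref{E:hole} holds for some $o\in A_n$.
\end{lem}

\begin{proof}
Put $N=q_n$ and $N'=q_{n+1}$. The constants may depend on $K$. Let $K'$ be large in terms of $K$.

\medskip
\emph{Case 1: $h_{n+1}(y)\leq K'/N'$.} We first find an index $j\in[1,3N']$ and a point $y^*$, in a cone over $x_j$ as in Lemma~\ref{L:cone} at level $n+1$, such that
\[|y-y^*|\lesssim\min\{\rho_{n+1}(j),\,|y-c_1|\}.\]
If $y\notin D_{n+1}$, we may take $y^*=y$. Otherwise, by Lemma~\ref{L:uniform}, some side of $D_{n+1}$ has harmonic measure $\gtrsim1$ from $y$. This side lies in the cones over its endpoints, so its diameter is $\lesssim\rho_{n+1}(j)$ for either endpoint $c_j$. Take for $y^*$ its point nearest to $y$, and use \eqref{E:beurling}.

Let $o=\psi(x_j+i\ell_{n+1}(x_j))\in\Gamma_{n+1}$. By Lemma~\ref{L:cone}, $|y-o|\lesssim\rho_{n+1}(j)\asymp d(o)$. If $j=1$, then $d(o)\asymp r_{n+1}$. If $j\neq1$, we use $|y^*-c_j|\lesssim d(y^*)\leq|y^*-c_1|$ to get
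\[\rho_{n+1}(j)\leq|c_j-c_1|\lesssim|y^*-c_1|\lesssim|y-c_1|.\]

\medskip
\emph{Case 2: $K'/N'<h_{n+1}(y)\leq K/N$.} Here $N'/N$ is large. Choose a reference point $c_j$ of level $n+1$ such that $\Phi_{n+1}(c_j)$ and $\Phi_{n+1}(y)$ have the same argument up to $O(1/N')$. Let $I$ be the gap of $x_1,\dots,x_N$ containing $x_j$. Label its endpoints $x_a,x_b$ so that the backward $\tau^N$-orbit of $x_a$ runs through $I$. Let
\[\Delta_i=[x_{a-iN},x_{a-(i+1)N}],\qquad 1\leq i\leq s,\]
be its successive fundamental intervals contained in $I$. Then $s\asymp N'/N$.

By Lemma~\ref{L:real}, each $|\Delta_i|$ is comparable to $\ell_{n+1}$ on $\Delta_i$, and adjacent ones are comparable. The interval $\Delta_1$ contains a cell of level $n$. So does $\Delta_{s-1}\cup\Delta_s$, which contains $[x_{b+2N},x_{b+N}]$. Hence $|\Delta_1|\asymp|\Delta_s|\asymp|I|$. By Section~\ref{SS:branches}, Yoccoz's lemma applies to $\tau^N$ on these intervals.

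Choose an integer $k\asymp N'h_{n+1}(y)$ with $k\leq s/4$. Then choose a block of indices $i_0\leq i<i_0+k$, with $k\leq i_0\leq s-2k$, whose intervals are within combinatorial distance $O(k/N')$ of $x_j$. By Yoccoz's lemma, these intervals have comparable lengths $\lesssim|I|/k^2$. Let $I'$ be their union, $x'$ its midpoint, and
\[o=\psi(x'+i|I'|).\]
If $K'$ is large, then so is $k$, and $\ell_{n+1}(x')\ll|I'|\ll\ell_n(x')$. Thus $o\in A_n$ and $o\notin D_{n+1}$.

Consider the $k$ points $p=p_{a-iN}$ of the block, given by Lemma~\ref{L:local}(a) at level $n+1$. Their lifts are evenly spread over $I'$ at height $\asymp|I'|/k$. So they satisfy the hypothesis of \eqref{E:row} in the half-disk of radius $1/2$ about $x'$, on which $\psi$ is univalent, with base point $x'+i|I'|$. By Lemma~\ref{L:uniform}, they also satisfy it in $D_{n+1}$, with base point $y$.

Apply \eqref{E:row} to $\psi$ and $1/(\psi-c_1)$ on the half-disk, and to $1/(z-o)$ and $z$ on $D_{n+1}$. Some point $p$ satisfies all four conclusions:
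\[|p-o|\lesssim d(o),\quad |o-c_1|\lesssim|p-c_1|,\quad |y-o|\lesssim|p-o|,\quad |p-c_1|\lesssim|y-c_1|.\]
Therefore $|y-o|\lesssim d(o)\leq|o-c_1|\lesssim|y-c_1|$.
\end{proof}

\subsection{Proof of Proposition~\ref{P:main}}
Let $\alpha$ be any irrational number. For fixed $n$, the functions $h_n$ of its noble approximants are equicontinuous on compact subsets of $\Omega$. The numbers $\delta_n$ are bounded by \eqref{E:finite}, because the limit points $c_j$ are not $0$. Passing to a subsequence, we obtain limit functions $h_n$ on $\Omega$ and limit numbers $\delta_n\geq0$.

These satisfy $h_n-h_{n+1}\leq\delta_n$, the bound \eqref{E:holder}, and Lemmas~\ref{L:loss} and~\ref{L:shallow}. By Lemma~\ref{L:real}(b), each $y\in\Omega$ has $h_n(y)=0$ for all large $n$. In view of Lemma~\ref{L:shallow}, it suffices to find $K$, $U$ and an infinite set $\NN$ such that
\begin{equation}\label{E:goal}
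h_{n+1}(y)\leq K/q_n\qquad\text{for all } n\in\NN,\ y\in U\cap\Omega.
\end{equation}

Put $C_2=4C_1$, so that $\sum_{i\geq k}C_1/q_i\leq C_2/q_k$. Call $n$ \emph{terminal} if
\[\sum_{i>n}\delta_i\leq C_1C_2/q_n.\]
For every $y\in\Omega$ we have $h_{n+1}(y)\leq\sum_{i>n}\delta_i$. So, if there are infinitely many terminal levels, we take them for $\NN$.

Otherwise, fix $M$ larger than all terminal levels. By \eqref{E:holder}, there is a neighborhood $U$ of $c_1$ such that $h_{M+1}\leq C_1/q_M$ on $U\cap\Omega$. For $n\geq M$, set
\[S_n=\frac1{C_1}\sum_{M<i\leq n}\delta_i,\qquad T_n=S_n+\frac{C_2}{q_n}.\]
No $k\geq M$ is terminal, so $T_k<\lim_{n\to\infty}S_n$. Hence $T_n>T_k$ for all large $n$, and the set of records
\[\NN=\{n\geq M:\ T_n\geq T_k\text{ for all } M\leq k\leq n\}\]
is infinite.

Let $n\in\NN$ and $y\in U\cap\Omega$. Let $k\in[M,n]$ be the largest index with $h_{k+1}(y)\leq C_1/q_k$. Lemma~\ref{L:loss} applies at the levels $k+1,\dots,n$ and gives
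\[h_{n+1}(y)\leq\frac{C_1}{q_k}-\sum_{k<i\leq n}\Big(\frac{\delta_i}{C_1}-\frac{C_1}{q_i}\Big)\leq T_k-S_n\leq T_n-S_n=\frac{C_2}{q_n}.\]
This is \eqref{E:goal}.\qed

\section{Ergodicity}\label{S:ergodicity}

\subsection{Density at the critical value}
\begin{propo}\label{P:saturated}
Let $\NN$ be as in Proposition~\ref{P:main}. For every measurable $E\subset J(f)$ of positive area, the sequence $(b_n)_{n\in\NN}$ is saturated.
\end{propo}

\begin{proof}
By Theorem~\ref{T:hedgehog}, the set $Z\cap J(f)$ and its preimages have zero area. By \cite{Ly83}, we may therefore choose a density point $z\in E$ whose orbit $(z_t)$ stays in $\Omega$ and satisfies $d(z_t)\to0$.

For large $n\in\NN$, the point $z$ is above $\Gamma_{n+1}$, and its orbit is eventually below it. Let $t=t(n)$ be the first time at which $y=z_{t+1}$ is below $\Gamma_{n+1}$. Then $t(n)\to\infty$. By Lemma~\ref{L:saturated}, it is enough to find a saturated sequence $o_n$ at bounded distance from $A_n$.

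If $z_t$ is within distance $R_0$ of $\Gamma_{n+1}$, take $o_n=z_t$ and use Lemma~\ref{L:orbit}(a).

Otherwise $z_t\in\cone$, by Lemma~\ref{L:crossing}. As $z_t$ is above $\Gamma_{n+1}$, it is at bounded distance from some $b_m$ with $m\leq n+1$, and $m\to\infty$ with $n$. By \eqref{E:scales},
\[r_{n+1}\lesssim r_m\asymp|y-c_1|\to0.\]
So $y\in U$ for large $n$, and Proposition~\ref{P:main} gives $o_n\in A_n$ with
\[|y-o_n|\lesssim d(o_n)\lesssim|y-c_1|.\]
For each fixed $R$, the ball $B_\Omega(o_n,R)$ is thus contained in a disk $B(y,r)$ with $r\lesssim|y-c_1|$, and it occupies a definite fraction of that disk. By Lemma~\ref{L:orbit}(b), the density of $f^{t+1}(E)$ in the ball tends to $1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:density}]
By \eqref{E:scales}, for fixed $R$ the ball $B_\Omega(b_n,R)$ has area $\lesssim r_n$, and $|f'|^2\lesssim r_n$ on it. By Proposition~\ref{P:saturated}, for $n\in\NN$ some image of $E$ covers $f(B_\Omega(b_n,R))$ up to a set of area $o(r_n^2)$. Now apply Lemma~\ref{L:mirror} with $A=1$ and $\varepsilon$ arbitrarily small.
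\end{proof}

\subsection{Ergodicity of the iterates}
\begin{proof}[Proof of Theorem~\ref{T:ergodic}]
Let $E$ and $E'$ be completely invariant subsets of $J(f)$ of positive area. By Theorem~\ref{T:density}, both have density more than $1/2$ in $B(c_1,r_n)$ for large $n\in\NN$. So they intersect, and $f$ is ergodic.

Suppose that $J(f)$ has positive area. Since $f$ is ergodic, any iterate of $f$ has finitely many ergodic components. They can be labeled $E_i$, $i\in\ZZ/s\ZZ$, so that $f^{-1}(E_{i+1})=E_i$ up to null sets.

For $k=q_{n-1}$ and $k=q_n$, the point $x_{-k}$ is within boundedly many cells of $0$. By Lemma~\ref{L:transport}, there is $R$ such that $f^k$ maps a definite part of $B_\Omega(b_n,R)$ onto $B_\Omega(b_n,1)$ with bounded distortion. By Proposition~\ref{P:saturated}, for large $n\in\NN$ a single component $E_i$ has density close to $1$ in $B_\Omega(b_n,R)$. Hence $E_{i+k}=E_i$. So $s$ divides the coprime integers $q_{n-1}$ and $q_n$, and $s=1$.
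\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:limit}]
For $r>0$, the set of points of $J(f)$ whose orbits avoid $B(c_1,r)$ is forward invariant. By Theorem~\ref{T:density} it has zero area, and so do its preimages. Thus almost every orbit in $J(f)$ accumulates on $c_1$, and hence on all of $\pc(f)$. The reverse inclusion is \cite{Ly83}. The basin of a measure is completely invariant, so the second assertion follows from Theorem~\ref{T:ergodic}.
\end{proof}

\subsection{Other quadratic polynomials}
\begin{proof}[Proof of Corollary~\ref{C:quadratic}]
Let $Q$ be a quadratic polynomial that is not infinitely renormalizable. If $Q$ has no irrationally neutral cycle, then $J(Q)$ has zero area by the theorem of Lyubich and Shishikura \cite{Ly91}.

Suppose that $Q$ has such a cycle, of period $p$. Then $Q^p$ has a quadratic-like restriction that is quasiconformally conjugate to some $P_\alpha$ near its filled Julia set \cite{DH}. The small filled Julia sets $K_0,\dots,K_{p-1}$ can meet only at repelling periodic points \cite{McM}. The postcritical set is a union of compact sets $X_i\subset K_i$, cyclically permuted by $Q$. By Theorem~\ref{T:hedgehog}, $Q^p$ is injective on each $X_i$.

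An infinite orbit accumulating on a repelling cycle also accumulates on a non-periodic preimage of that cycle. By injectivity, $X_i$ therefore contains no repelling periodic point. So the sets $X_i$ are pairwise disjoint.

Almost every orbit in $J(Q)$ tends to their union \cite{Ly83}, and eventually follows them in cyclic order. It then stays in the domain of the quadratic-like restriction, so it lands in the small Julia set. Quasiconformal maps preserve null sets, and the corollary follows from Theorem~\ref{T:ergodic}.
\end{proof}

\end{document}
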